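\documentclass[11pt,a4paper,reqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}\newcommand{\cB}{\mathcal B}\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}\newcommand{\cG}{\mathcal G}\newcommand{\cT}{\mathcal T}
\newcommand{\pa}{\partial}\newcommand{\di}{\mathrm d}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

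\title{\bf Stokes waves with steep capillary ripples\\ and the limit of vanishing surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We study periodic traveling water waves with constant vorticity, in finite or infinite depth, when the surface tension $\kappa$ is small. We prove that every regular even gravity Stokes wave, of {\it any} amplitude, is the limit of exact gravity-capillary waves carrying about $1/\kappa$ ripples whose steepness does {\it not} tend to zero. The ripples are modulated Crapper waves, and they may overhang or trap a bubble. Conversely, every sequence of waves with $\kappa\to0$ which stays away from surface stagnation and from conformal degeneracy converges, up to a subsequence, to a gravity Stokes wave covered by such ripples. Their steepness along the whole surface is determined by one number.

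\section{Introduction and main results}

A long gravity wave and a short capillary wave can travel at the same speed. This resonance makes the limit of vanishing surface tension a singular one for steady water waves. We consider a 2-dimensional inviscid, incompressible fluid with constant vorticity $\gamma\in\R$, gravity $g>0$, surface tension $\kappa\ge0$ and depth $h\in(0,+\infty]$, and we look for $2\pi$-periodic traveling waves, called Stokes waves.

Barbieri, Berti, Maspero and Mazzucchelli \cite{BBMM} proved that Stokes waves bifurcate from the flat surface at every resonance. Their solutions lie in a small neighborhood of the flat state, which depends on the resonance. The goal of this paper is to describe the resonant waves, for small $\kappa$, when {\it neither} the long wave {\it nor} the ripples have small slope. We construct such waves in Theorem \ref{thm:ex}. We prove in Theorem \ref{thm:lim} that, in the absence of stagnation and degeneracy, no other behavior occurs as $\kappa\to0$.

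\smallskip
Small resonant waves go back to Wilton \cite{Wi}. Rigorous constructions were given by Reeder-Shinbrot \cite{RS} and Jones-Toland \cite{JT}, see also \cite{BBM} for 3D fluids. Global bifurcation theory produces continua of gravity-capillary waves, see Wahl\'en-Weber \cite{WW}, but it does not describe their fine structure. Crapper \cite{C57} found explicit pure capillary waves of any steepness. They persist under a weak gravity, by Akers-Ambrose-Wright \cite{AAW} and C\'ordoba-Enciso-Grubic \cite{CEG}, and also with constant vorticity, by de Boeck \cite{dB}. In our scaling these are uniform trains of ripples on a {\it flat} stream.

Ripples riding on a non-flat gravity wave are known as parasitic capillary waves. Longuet-Higgins \cite{LH} gave a linear theory. In 1970 Crapper \cite{C70} proposed to describe steep ripples by his exact solution, slowly modulated according to Whitham's averaging method \cite{Wh}. The leading order picture below is the one of that formal theory, without wind and damping. The computations in \cite{SV,CS,SMT} display a growing number of branches of rippled waves as $\kappa\to0$, and Shelton-Trinh \cite{ST} derived formal asymptotics for exponentially small ripples. As far as we know, neither the existence of waves with steep modulated ripples nor a description of the possible limits as $\kappa\to 0$ has been proved. For the Cauchy problem with fixed smooth data the limit is regular, see Ambrose-Masmoudi \cite{AM}.
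\\[1mm]
{\bf The water waves equation.}
We use conformal variables, as in Constantin-Varvaruca \cite{CV} and Martin \cite{Ma}. For a function $f$ on $\T:=\R/2\pi\Z$ we denote by $[f]$ its average and set $\Pi f:=f-[f]$. Let $H$ and $T$ be the Fourier multipliers with symbols $-i\coth(hj)$ and $-i\tanh(hj)$, $j\neq0$, vanishing on the constants. Both symbols equal $-i\,\mathrm{sign}(j)$ if $h=+\infty$. Let $\Lambda:=H\pa_x$. The free surface is the curve
$$
z(x)=x+Hw(x)+iw(x)\,,\qquad w:\T\to\R\,.
$$
The map $z$ extends holomorphically to the strip $\{x+iy:-h<y<0\}$. If $h<+\infty$ it sends $y=-h$ to a flat bed at height $[w]-h$. Thus $h$ is the conformal depth. In the strip the stream function solves $\Delta\psi=\gamma|z'|^2$ and is constant on each boundary line. Its normal derivative on $y=0$ is
\begin{equation}\label{Psi}
\Psi=\Psi(w,c):=c+\gamma\,\Pi\big(w+w\Lambda w-\tfrac12\Lambda(w^2)\big)\,,
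\end{equation}
where $c$ is the speed of the wave. In the moving frame the fluid runs along the surface with speed $|\Psi|/|z'|$, and Bernoulli's law reads
\begin{equation}\label{WW}
\cF_\kappa(w,c):=\frac{\Psi^2}{2|z'|^2}+gw-\kappa K=0\,,\qquad K:=\frac1{|z'|}\Im\frac{z''}{z'}\,.
\end{equation}
Adding a constant to $w$ changes neither $z'$ nor $\Psi$. We have used this to set the Bernoulli constant to zero.

\begin{definition}
A {\bf Stokes wave} is a smooth solution $(w,c)$ of \eqref{WW} such that $\Psi>0$, and $z'$ does not vanish and has winding number zero. It is {\bf embedded} if $z$ is injective on $\R$ and lies above the bed. An even Stokes wave $(w_0,c_0)$ with $\kappa=0$ is {\bf regular} if
$$
\di\cF_0(w_0,c_0):H^2_e(\T)\times\R\to H^1_e(\T)
$$
is onto, and {\bf nondegenerate} if $\di_w\cF_0(w_0,c_0)$ is already onto. The index $e$ denotes even functions.
\end{definition}

By Schwarz reflection and the argument principle, the condition on $z'$ means that it has no zeros in the closed strip. Then
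\begin{equation}\label{logz}
\log z'=-\tau+iT\tau\,,\qquad\tau:=-\log|z'|\,.
\end{equation}
{\bf Crapper waves.}
For $A\in(-1,1)$ and $\zeta:=e^{-i\theta}$ let
\begin{equation}\label{crapper}
\mu:=\frac{2A}{1+A^2}\,,\quad b:=\frac{1+A^2}{1-A^2}=\frac1{\sqrt{1-\mu^2}}\,,\quad
r_\mu(\theta):=\frac{1+A\zeta}{1-A\zeta}\,,\quad C_\mu(\theta):=\frac{-4iA\zeta}{1+A\zeta}\,.
\end{equation}
The Crapper wave of steepness $\mu\in(-1,1)$ is the curve $\theta\mapsto\theta+C_\mu(\theta)$. Its derivative is $r_\mu^{-2}$ and its maximal inclination is $2\arcsin|\mu|$. It overhangs for $|\mu|>1/\sqrt2$ and touches itself when $|\mu|$ reaches
$$
\mu_*:=\Big(\max_{0<\theta<\pi}\Big(\frac{2\sin\theta}\theta-\cos\theta\Big)\Big)^{-1}\approx0.754\,.
$$
{\bf Main results.}
Given a Stokes wave $(w_0,c_0)$ with $\kappa=0$, let $q:=\Psi_0/|z_0'|=\sqrt{-2gw_0}$ be its surface speed and $q_*:=\max q$. For $|a|<1/q_*$ we define
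\begin{equation}\label{law}
\mu(x):=a\,q(x)\,,\qquad k(x):=\frac{q(x)^2\,|z_0'(x)|}{\sqrt{1-a^2q(x)^2}}\,,\qquad\ell(a):=[k]\,,\qquad a_*:=\frac{\mu_*}{q_*}\,.
\end{equation}
The function $\ell$ is even and strictly increasing in $|a|$.

\begin{theorem}\label{thm:ex}{\bf (Stokes waves with steep ripples)}
Let $g>0$, $\gamma\in\R$, $h\in(0,+\infty]$, let $(w_0,c_0)$ be a regular gravity Stokes wave, and let $I$ be a compact subset of $\{0<|a|<1/q_*\}$. There are $n_0,C>0$ such that, for any integer $n\ge n_0$ and any $a\in I$, there is an even Stokes wave $(w,c)$ with surface tension $\kappa=\ell(a)/n$ satisfying
\begin{equation}\label{asym}
|c-c_0|+\|z-z_0\|_{L^\infty}+\|\Psi-\Psi_0\|_{L^\infty}+\sup_x\big|z'(x)-z_0'(x)\,r_{aq(x)}(\vartheta(x))^{-2}\big|\le C\kappa\,.
\end{equation}
The phase $\vartheta$ is smooth and odd, $\vartheta(x+2\pi)=\vartheta(x)+2\pi n$ and $|\kappa\vartheta'-k|\le C\kappa$. For each $n$ the map $a\mapsto(w,c)\in H^2\times\R$ is continuous. If $(w_0,c_0)$ is nondegenerate one can take $c=c_0$.
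\end{theorem}

No small value of the surface tension is excluded: given $\kappa$, each integer $n\in\ell(I)/\kappa$ produces a wave. As in \cite{BBMM}, two waves are geometrically distinct if they do not differ by a translation or a reflection.

\begin{corollary}\label{cor}{\bf (Multiplicity, overhangs and bubbles)}
Assume also that $(w_0,c_0)$ is embedded.
\begin{itemize}
\item[(i)] For $n$ large the waves of Theorem \ref{thm:ex} are embedded if $|a|<a_*$, overhang if $|a|q_*>1/\sqrt2$, and intersect themselves if $|a|>a_*$. This holds locally uniformly in $a$.
\item[(ii)] Let $I$ be a neighborhood of $a_*$. For every large $n$ there is a value $a_n$, with $a_n\to a_*$, at which the wave touches itself: it is a $C^1$ limit of embedded waves and it is not injective.
\item[(iii)] If $(w_0,c_0)$ is nondegenerate and has minimal period $2\pi$, the number $\mathcal N(\kappa)$ of geometrically distinct embedded Stokes waves with surface tension $\kappa$ and speed $c_0$ satisfies
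$$
\liminf_{\kappa\to0}\kappa\,\mathcal N(\kappa)\ge2\big(\ell(a_*)-\ell(0)\big)>0\,.
$$
\end{itemize}
\end{corollary}

The second theorem is a converse. It assumes neither symmetry nor any property of the linearized operator.

\begin{theorem}\label{thm:lim}{\bf (The limit of vanishing surface tension)}
Let $g>0$, $\gamma\in\R$, $h\in(0,+\infty]$, and let $(w_j,c_j)$ be Stokes waves with surface tension $\kappa_j\to0^+$ such that, for some $C>0$,
\begin{equation}\label{nostag}
C^{-1}\le|z_j'|\le C\,,\qquad C^{-1}\le\Psi_j\le C\qquad\text{on }\T\,.
\end{equation}
Then, along a subsequence, $(w_j,c_j)$ converges uniformly to a gravity Stokes wave $(w_0,c_0)$, and there is a constant $a\in[0,1/q_*)$ with the following property. For any $x_j\to x$ there are $\alpha_j,\varphi_j\in\R$ such that
\begin{equation}\label{blow}
z_j'(x_j+\kappa_jt)-e^{i\alpha_j}z_0'(x)\,r_{aq(x)}\big(k(x)t+\varphi_j\big)^{-2}\to0\quad\text{locally uniformly in }t\,,
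\end{equation}
with $k$ as in \eqref{law}. For almost every $x$ one can take $\alpha_j=0$ when $x_j\equiv x$. If the waves are embedded then $a\le a_*$.
\end{theorem}

For $\gamma=0$, condition \eqref{nostag} just says that the surface speed is bounded and bounded away from zero. The length of one period converges to $\int_\T(2b-1)|z_0'|\,dx$, where $b=(1-a^2q^2)^{-1/2}$. So the constant $a$ measures the loss of strong compactness. By the two theorems and a diagonal argument, the values of $a$ which occur over a regular wave form exactly the interval $[0,1/q_*)$. If all the waves are required to be embedded, they form exactly $[0,a_*]$.

\begin{remark}{\bf (Regular waves)}
They exist for all $(g,\gamma,h)$. At the flat state $w=-c^2/(2g)$ the operator $\di_w\cF_0$ multiplies the constants by $g$, and $\cos jx$ by $g+\gamma c-c^2j\coth(hj)$. The roots in $c$ are simple and $j\coth(hj)$ is increasing. Hence the Crandall-Rabinowitz theorem applies, and the small non-flat waves on the bifurcating curve are regular.

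There are also nondegenerate waves of large amplitude. If $\gamma=0$, $h=+\infty$ and $v:=w+c^2/(2g)$, then
$$
(1+\Lambda w)\cF_0+H(w'\cF_0)=g\big(v+v\Lambda v+\tfrac12\Lambda(v^2)\big)-c^2\Lambda v
$$
is Babenko's operator. By Buffoni-Dancer-Toland \cite{BDT,BT} there is a path of even Stokes waves which starts at the flat state and approaches stagnation at the crest, and on which the linearized Babenko operator is invertible on even functions except at isolated points. At all the other points $\di_w\cF_0$ is injective. It is then onto, being Fredholm of index zero.
\end{remark}

\begin{remark}
We prove existence only over even regular waves, and we claim no uniqueness. The constants in Theorem \ref{thm:ex} are not uniform as $a\to0$, so the exponentially small ripples of \cite{ST} are not resolved. The conformal depth is kept fixed, and the mean depth differs from that of $w_0$ by $O(\kappa)$.
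\end{remark}

\noindent{\bf Ideas of the proofs.}
The solutions are not $C^1$-close to $w_0$ nor, if $w_0$ is not flat, to a Crapper wave. The linearized operator is nearly singular, because the ripples can be shifted slowly at almost no cost, and it is coupled nonlocally to the long wave. We lift \eqref{WW} to a two-dimensional torus, in the spirit of Luke \cite{Lu}. One component of the lifted equation is divisible by $\kappa$ and expresses the conservation of wave action. After this division the system has a right inverse at $\kappa=0$. This yields approximate solutions to any order. It also inverts the linearized operator on frequencies within $n^{9/10}$ of $n\Z$. The other frequencies are treated by an explicit Bloch analysis of Crapper waves. Theorem \ref{thm:lim} follows from a blow-up argument, a Liouville theorem and an almost conserved nonlocal quantity.

In Section \ref{sec:crapper} we study Crapper waves and their linearized operator. Section \ref{sec:two} contains the two-scale reduction. Theorem \ref{thm:ex} and Corollary \ref{cor} are proved in Section \ref{sec:ex}, and Theorem \ref{thm:lim} in Section \ref{sec:lim}. Appendix \ref{sec:app} contains a lemma on oscillating functions and the Liouville theorem. We shall use Calder\'on's commutator estimate \cite{Ca}: since $\Lambda-|D_x|$ is smoothing,
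\begin{equation}\label{cald}
\|[\Lambda,w]f\|_{L^2}\le C\|w\|_{W^{1,\infty}}\|f\|_{L^2}\,.
\end{equation}

\section{Crapper waves and their linearized operator}\label{sec:crapper}

We denote by $\la\cdot\ra$ the average in $\theta$, by $\cH$ the Hilbert transform in $\theta$, with symbol $-i\,\mathrm{sign}(l)$, and we set $|D|:=\cH\pa_\theta$. We write $r=r_\mu$, $\sigma=\sigma_\mu:=\log|r|^2$ and $\theta+C_\mu=X+iY$. The functions $\sigma$ and $Y$ are even, and $r_{-\mu}(\theta)=r_\mu(\theta+\pi)$.

\begin{lemma}
Let $P:=(1-A^4)/|1-A^2\zeta^2|^2$. Then $r^{-2}=e^{-\sigma+i\cH\sigma}$, $\la\sigma\ra=0$, and
\begin{gather}
b|D|\sigma=\sinh\sigma\,,\qquad\cosh\sigma=2bP-1\,,\qquad b\Im r^{-2}=-e^{-\sigma}\sigma_\theta\,,\label{id1}\\
\la e^{\pm\sigma}\ra=2b-1\,,\quad\la\bar r/r\ra=\tfrac2b-1\,,\quad\la e^{-\sigma}r^{-2}\ra=2b^3-1\,,\quad\la Y|D|Y\ra=2(b^2-1)\,.\label{id2}
\end{gather}
\end{lemma}

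\begin{proof}
The function $\log r$ is holomorphic for $|\zeta|\le1$ and vanishes at $\zeta=0$. This gives the first two claims. With $d:=|1-A^2\zeta^2|^2$ one computes
$$
|D|\sigma=\frac{4A(1-A^2)\cos\theta}d\,,\quad\sinh\sigma=\frac{4A(1+A^2)\cos\theta}d\,,\quad\cosh\sigma+1=\frac{2(1+A^2)^2}d\,.
$$
Moreover $e^{-\sigma}=2b\Re r^{-1}-1$ and $\pa_\theta r^{-1}=\frac i2(1-r^{-2})$. This proves \eqref{id1}. If $f(\zeta)$ is holomorphic, Cauchy's formula gives $\la\bar r^{\pm1}f\ra=2f(\pm A)-f(0)$. Since $r=b^{\pm1}$ at $\zeta=\pm A$, the first three averages follow. The last one is $8\sum_{l\ge1}lA^{2l}$.
\end{proof}

\begin{lemma}\label{lem:geo}
The argument of $r_\mu^{-2}$ ranges over $[-2\arcsin|\mu|,2\arcsin|\mu|]$, and $1/\sqrt2<\mu_*<1$. The Crapper curve is injective if $|\mu|<\mu_*$. If $|\mu|>\mu_*$ it has a self-intersection which persists under $C^1$-small perturbations.
\end{lemma}

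\begin{proof}
Let $\mu>0$. The first claim holds because $r$ describes the circle of center $b$ and radius $b\mu$. We have
$$
X=\theta-\frac{2\mu\sin\theta}{1+\mu\cos\theta}\,,\qquad Y=\frac{2\sqrt{1-\mu^2}}{1+\mu\cos\theta}-2\,,
$$
so $Y_\theta>0$ on $(0,\pi)$. On this interval $X<\pi$, and $X>0$ everywhere if and only if $\mu<\mu_*$. In that case the curve is injective, by symmetry and periodicity. For $\mu=1/\sqrt2$ we have $X_\theta\ge0$, hence $\mu_*>1/\sqrt2$. Taking $\theta=\pi/2$ shows $\mu_*\le\pi/4$. If $\mu>\mu_*$ then $X$ changes sign in $(0,\pi)$. The arcs $\theta\in(0,\pi)$ and $\theta\in(-\pi,0)$ are then graphs over the vertical axis whose difference changes sign. This property is stable.
\end{proof}

The linearization of $b|D|\sigma=\sinh\sigma$ has the Bloch operators
$$
L_\xi:=b|D+\xi|-\cosh\sigma:H^1(\T)\to L^2(\T)\,,\qquad|\xi|\le\tfrac12\,,\quad D:=-i\pa_\theta\,.
$$
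Okamoto-Sh\=oji used a three-term recurrence to exclude periodic bifurcations from Crapper waves, see \cite{OS}. We need a quantitative statement for all $\xi$.

\begin{proposition}\label{prop:bloch}{\bf (Bloch operators)}
For $\mu\ne0$ the kernel of $L_0$ is spanned by $\sigma_\theta$. For $\xi\neq0$ the operator $L_\xi$ is invertible and $\|L_\xi^{-1}\|_{L^2\to H^1}\le C\xi^{-2}$, locally uniformly in $0<|\mu|<1$.
\end{proposition}

\begin{proof}
We may assume $A>0$. Multiplying by $e^{i\xi\theta}$, we let $b|D|+1-2bP$ act on the frequencies $m\in\xi+\Z$. Since $P$ is $\pi$-periodic, these split into two invariant classes $1+t+2\Z$, one with $t=\xi$ and one with $\frac12\le|t|\le1$. Set $v:=Pu$. The $m$-th Fourier coefficient of $(b|D|+1-2bP)u$ is $\frac{b|m|+1}{1-A^4}(J_tv)_m$, where
$$
(J_tv)_m:=(1+A^4)v_m-A^2(v_{m+2}+v_{m-2})-\frac{2(1-A^4)}{|m|+b^{-1}}\,v_m\,,\qquad m\in1+t+2\Z\,.
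$$
The operator $J_t$ is selfadjoint on $\ell^2$ and norm continuous in $(t,A)$. It is a compact perturbation of an invertible operator. The sequences
$$
v^\pm_m:=A^{\pm m}(b^{-1}\pm m)
$$
solve $(J_tv^\pm)_m=0$ for $\pm m\ge0$, as one checks by substitution. The Wronskian of two solutions is constant. Hence an element of $\ker J_t$ is a multiple of $v^+$ for $m\ge t-1$ and a multiple of $v^-$ for $m\le t+1$. Using $1-b^{-1}=A^2(1+b^{-1})$ we find
\begin{equation}\label{wr}
v^+_{t+1}v^-_{t-1}-v^+_{t-1}v^-_{t+1}=(A^{-2}-A^2)\,t^2\,.
\end{equation}
So $J_t$ is invertible for $t\ne0$, and $\ker J_0$ is one-dimensional. Since $L_0\sigma_\theta=0$, only the bound for small $t$ remains.

For small $t$ the operator $J_t$ has a single eigenvalue $e(t)$ near zero, with a unit eigenvector $\phi$. Let $\tilde v$ be equal to $v^+$ for $m\ge t-1$ and to $(v^+_{t-1}/v^-_{t-1})v^-$ for $m\le t-1$. Then $J_t\tilde v$ is supported at $m=t-1$, and \eqref{wr} gives
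$$
e(t)\,(\phi,\tilde v)_{\ell^2}=-(1-A^4)\,t^2\,\phi_{t-1}/v^-_{t-1}\,.
$$
At $t=0$ the vectors $\phi$ and $\tilde v$ are proportional, and $\tilde v_{-1}=A^{-1}(b^{-1}-1)\ne0$. Hence $|e(t)|\ge t^2/C$.
\end{proof}

\section{The two-scale reduction}\label{sec:two}

In this section and in the next one $(w_0,c_0)$ is regular. All the constants are uniform in $a\in I$.

A {\it profile} is a quadruple $U=(w,c,W,k)$. Here $w,k$ are even functions of $x\in\T$, $c\in\R$, and $W$ is a real function on $\T^2$ with $\la W\ra=0$. We require $W$ to be even, namely $W(-x,-\theta)=W(x,\theta)$. The profile represents the surface $w+\kappa W(x,\vartheta(x))$ with $\kappa\vartheta'=k$. Accordingly we make in \eqref{Psi}-\eqref{WW} the substitutions
\begin{equation}\label{subst}
w\leadsto w+\kappa W\,,\qquad\kappa\pa_x\leadsto\pa:=k\pa_\theta+\kappa\pa_x\,,\qquad H\leadsto H\la\cdot\ra+\cH\,,
\end{equation}
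and we let $\Pi$ subtract the average over $\T^2$. With
$$
z':=1+\Lambda w+iw'\,,\qquad Z:=(\cH+i)W\,,\qquad p:=z'+\pa Z\,,
$$
the result is
\begin{align}
\cB(U,\kappa)&:=\frac{(\Psi(w,c)+\kappa\gamma\Psi_1)^2}{2|p|^2}+g(w+\kappa W)-\frac1{|p|}\Im\frac{\pa p}p\,,\label{B}\\
\Psi_1&:=\Pi\Big(\Im(\overline{z'}Z)+W\pa\cH W-\tfrac12\pa\cH(W^2)-\tfrac\kappa2\Lambda\la W^2\ra\Big)\,.\notag
\end{align}
For each $x$ the function $Z$ extends holomorphically to $|\zeta|<1$ and vanishes at $\zeta=0$. We only consider profiles for which the extension of $p$ has no zeros in $|\zeta|\le1$.

For $\kappa=0$ put $Q:=\Psi(w,c)/|z'|$, $\varsigma:=-\log|p/z'|$ and $\beta:=k/(Q^2|z'|)$. Then $\la\varsigma\ra=0$ and $p=z'e^{-\varsigma+i\cH\varsigma}$. Therefore
\begin{equation}\label{B0}
\cB(U,0)=\cF_0(w,c)+Q^2e^\varsigma\big(\sinh\varsigma-\beta|D|\varsigma\big)\,.
\end{equation}
Conversely $(w,c,\varsigma,\beta)$ determines $U$, through
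\begin{equation}\label{coord}
k=\beta Q^2|z'|\,,\qquad Z=\frac{z'}k\,\pa_\theta^{-1}\big(e^{-\varsigma+i\cH\varsigma}-1\big)\,,\qquad W=\Im Z\,.
\end{equation}
For {\it any} smooth even function $\mu(x)$ with $|\mu|<1$, let $U[\mu]$ be the profile with $(w,c,\varsigma,\beta)=(w_0,c_0,\sigma_\mu,b)$. It has
$$
k=bq^2|z_0'|\,,\qquad Z=z_0'C_\mu/k\,,\qquad p|_{\kappa=0}=z_0'r_\mu^{-2}\,,
$$
and $\cB(U[\mu],0)=0$ by \eqref{id1}. The function $\mu$ is selected at the next order, by testing $\cB$ with the odd function
$$
\nu:=\Im(\bar pZ_\theta)\,.
$$

\begin{lemma}\label{lem:action}{\bf (Wave action)}
For every profile, $\la\cB\nu\ra=0$ at $\kappa=0$. Thus $\cM(U,\kappa):=\kappa^{-1}\la\cB\nu\ra$ extends smoothly to $\kappa=0$. It is odd in $x$, and
\begin{equation}\label{action}
\cM(U[\mu],0)=-\pa_x\big(\mu^2/q^2\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
We treat the three terms of \eqref{B} in turn. We have $\nu/|p|^2=\Im(Z_\theta/p)$. This has zero average, because $Z_\theta/p$ is holomorphic and vanishes at $\zeta=0$. Next let $\cA:=\la W|D|W\ra$. Since $\nu=\Im\big((\overline{z'}+\kappa\overline{Z_x})Z_\theta\big)$,
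$$
\la\nu\ra=-\kappa\cA'\,,\qquad\la W\nu\ra=-w'\cA+O(\kappa)\,.
$$
Finally let $\mathsf e:=p/|p|$. Then $|p|^{-1}\Im(\pa p/p)\,\nu=\Re(\overline{\pa\mathsf e}\,Z_\theta)$ and $\Re(\bar{\mathsf e}\,\pa Z_\theta)=\pa_\theta|p|$. So the average of the former expression is $\kappa\pa_x\la\Re(\bar{\mathsf e}Z_\theta)\ra$. This proves the first claim, and
\begin{equation}\label{M0}
\cM(U,0)=\gamma\Psi\la\Psi_1\Im(Z_\theta/p)\ra-\pa_x\big(gw\cA+\la\Re(\bar{\mathsf e}Z_\theta)\ra\big)\,.
\end{equation}
The parity of $\cM$ follows since $\cB$ is even.

Now let $U=U[\mu]$ and $\kappa=0$. Then $\Im(Z_\theta/p)=-k^{-1}\Im r^2$ is odd in $\theta$. We claim that $\Psi_1$ is even in $\theta$. Indeed $\Im(\overline{z_0'}Z)=|z_0'|^2Y/k$. The quadratic expression $W|D|W-\frac12|D|(W^2)$ only couples frequencies of opposite signs. So it does not change when $Z$ is multiplied by a number of modulus one, and it can be computed with $|z_0'|Y/k$ in place of $W$. This proves the claim, and the first term of \eqref{M0} vanishes.

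Using $gw_0=-q^2/2$, $|z_0'|/k=1/(bq^2)$ and \eqref{id2}, we get
$$
gw_0\cA=-\frac{b^2-1}{b^2q^2}=-\frac{\mu^2}{q^2}\,,\qquad
\la\Re(\bar{\mathsf e}Z_\theta)\ra=\frac{\la e^{-\sigma}\ra-\la\bar r/r\ra}{bq^2}=\frac{2\mu^2}{q^2}\,.\qedhere
$$
\end{proof}

From now on $\mu=aq$ and $U_0:=U[aq]$. Let $\nu_0$ be the function $\nu$ at $(U_0,0)$. By \eqref{id1}, for each $x$ it is a nonzero multiple of $e^{-\sigma}\sigma_\theta$. Let $\mathsf P$ be the $L^2_\theta$-orthogonal projector onto $\nu_0^\perp$. The {\it reduced system} is
$$
\cE(U,\kappa):=\big(\mathsf P\cB(U,\kappa),\,\cM(U,\kappa)\big)=0\,.
$$
It is solved by $(U_0,0)$.

Let $X^m$ be the space of increments $V=(\hat w,\hat c,\hat W,\hat k)$ of profiles with $[\hat k]=0$, with the norm of $H^{m+1}\times\R\times H^m(\T;H^2_\theta)\times H^m$. In the nondegenerate case we also impose $\hat c=0$. Let $Y^m$ be the space of pairs $(f,\omega)\in H^m(\T;L^2_\theta)\times H^{m-1}$ with $f=\mathsf Pf$ even and $\omega$ odd. We write $\|\cdot\|_m$ for these norms and for that of $H^m(\T;L^2_\theta)$.

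\begin{proposition}\label{prop:G}{\bf (The reduced system at $\kappa=0$)}
The operator $\di_U\cE(U_0,0)$ has a right inverse $\cG$, bounded from $Y^m$ to $X^m$ for every $m\ge1$. It maps smooth functions to smooth functions and depends continuously on $a$.
\end{proposition}

\begin{proof}
{\it Step 1: the long wave.} For any $\kappa$, the differential of \eqref{WW} is
\begin{equation}\label{lin}
\begin{aligned}
\di\cF_\kappa[\hat w,\hat c]&=\frac{\Psi\hat\Psi}{|z'|^2}+g\hat w-\Big(\frac{\Psi^2}{|z'|^2}-\kappa K\Big)\Re\frac{\hat z'}{z'}-\frac\kappa{|z'|}\pa_x\Im\frac{\hat z'}{z'}\,,\\
\hat z'&=(H+i)\hat w'\,,\qquad\hat\Psi=\hat c+\gamma\Pi\big((1+\Lambda w)\hat w-[\Lambda,w]\hat w\big)\,.
\end{aligned}
\end{equation}
Fix a bounded right inverse of $\di\cF_0(w_0,c_0)$, with $\hat c=0$ in the nondegenerate case. Since $w_0$ is smooth, $\hat w\mapsto\hat\Psi$ has order zero. Moreover $\Im(\hat z'/z_0')=-T\Re(\hat z'/z_0')$. By \eqref{lin} and induction, the right inverse is bounded from $H^m_e$ to $H^{m+1}_e\times\R$ for all $m\ge1$.

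{\it Step 2: the first equation.} In the coordinates \eqref{coord}, formula \eqref{B0} gives
$$
\di\cB(U_0,0)V=\di\cF_0[\hat w,\hat c]-q^2e^\sigma\big(L_0\hat\varsigma+\hat\beta|D|\sigma\big)\,.
$$
Let $f=\mathsf Pf$. Then $e^{-\sigma}f\perp\sigma_\theta$. By Proposition \ref{prop:bloch}, for each $x$ there is a unique $u\perp\sigma_\theta$ with $L_0u=-q^{-2}e^{-\sigma}f$. We choose
$$
\hat\varsigma:=u-\la u\ra\,,\qquad\hat\beta:=-b\la u\ra\,,\qquad\di\cF_0[\hat w,\hat c]=q^2\la u\ra\,.
$$
Since $L_01=-\cosh\sigma$ and $b|D|\sigma=\sinh\sigma$, we have $L_0\hat\varsigma+\hat\beta|D|\sigma=L_0u+\la u\ra e^{-\sigma}$. Thus $\di\cB\,V=f$. By \eqref{coord}, $\|V\|_m\le C_m\|f\|_m$, although $[\hat k]$ may not vanish yet.

{\it Step 3: the second equation.} By \eqref{M0}, $\|\di\cM\,V\|_{H^{m-1}}\le C_m\|V\|_m$. We add to $V$ the derivative of $U[\mu]$ in an even direction $\hat\mu(x)$. This does not change $\di\cB\,V$. By \eqref{action} it adds $-2a\,\pa_x(\hat\mu/q)$ to $\di\cM\,V$. Odd functions have zero average, so we can achieve $\di\cM\,V=\omega$ with $\hat\mu\in H^m$. The function $\hat\mu$ is determined up to a constant multiple of $q$. The choice $\hat\mu=q$ adds $\ell'(a)=a[q^4b^3|z_0'|]\ne0$ to $[\hat k]$. Hence exactly one constant gives $[\hat k]=0$.

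All the steps preserve parity and smoothness, and are continuous in $a$.
\end{proof}

\begin{lemma}\label{lem:approx}{\bf (Approximate profile)}
There are smooth $U_1,\dots,U_{20}\in\bigcap_mX^m$, continuous in $a$, such that $U_\kappa:=\sum_{i=0}^{20}\kappa^iU_i$ satisfies $\cB(U_\kappa,\kappa)=O(\kappa^{21})$ in every $C^m$ norm. Moreover $R:=\mathrm{Id}-\di_U\cE(U_\kappa,\kappa)\,\cG$ satisfies
\begin{equation}\label{R}
\|Ry\|_m\le C_m\big(\kappa\|y\|_{m+1}+\kappa^2\|y\|_{m+2}\big)\,,\qquad m\ge1\,.
\end{equation}
\end{lemma}

\begin{proof}
The coefficient of $\kappa^i$ in the Taylor expansion of $\cE(U_\kappa,\kappa)$ is $\di_U\cE(U_0,0)U_i$ plus a smooth term depending only on $U_0,\dots,U_{i-1}$. We cancel these coefficients in turn using $\cG$. Then $\mathsf P\cB$ and $\la\cB\nu\ra$ are $O(\kappa^{21})$. So is $\cB$, because $\nu=\nu_0+O(\kappa)$.

In \eqref{B} each $x$-derivative falling on $z'$, $W$ or $k$ carries a factor $\kappa$. Hence, at $(U_\kappa,\kappa)$, both $\di\cB\,V$ and $\di\la\cB\nu\ra V$ have the form $\sum_{i=0}^2\cT_i(\kappa)(\kappa\pa_x)^iV$. The operators $\cT_i$ are bounded for each norm $\|\cdot\|_m$, $m\ge0$, and are smooth in $\kappa$. This gives \eqref{R} for the first component. For the second one $\cT_0(0)=0$ by Lemma \ref{lem:action}, and
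$$
\di\cM\,V=\kappa^{-1}\cT_0(\kappa)V+\cT_1(\kappa)\pa_xV+\kappa\cT_2(\kappa)\pa_x^2V\,.
$$
In $H^{m-1}$ this differs from its value at $\kappa=0$ by $O(\kappa\|V\|_{m+1})$.
\end{proof}

\section{Construction of the rippled waves}\label{sec:ex}

Let $\kappa=\ell(a)/n$ and write $U_\kappa=(w_\kappa,c_\kappa,W_\kappa,k_\kappa)$. Since $[k_\kappa]=n\kappa$, the functions
$$
\vartheta(x):=\frac1\kappa\int_0^xk_\kappa\,,\qquad s(x):=\frac{\vartheta(x)}n
$$
are a phase as in Theorem \ref{thm:ex} and an odd diffeomorphism of $\T$. All the derivatives of $s$ and of its inverse are bounded uniformly in $n$. For a function $F$ on $\T^2$ we set $F^\sharp(x):=F(x,\vartheta(x))$. The next lemma is proved in Appendix \ref{app:osc}.

\begin{lemma}\label{lem:osc}
We have $\|F^\sharp\|_{L^2}\le C\|F\|_1$ and, for any $m\ge5$,
$$
\big\|HF^\sharp-(H\la F\ra+\cH F)^\sharp\big\|_{H^3}+\big|[F^\sharp]-[\la F\ra]\big|\le C_m\kappa^{m-4}\|F\|_m\,.
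$$
\end{lemma}

The approximate solution is $w_{\rm ap}:=(w_\kappa+\kappa W_\kappa)^\sharp$, with speed $c_\kappa$. Let $\cL:=\di\cF_\kappa(w_{\rm ap},c_\kappa)$. The map $\sharp$ respects products, and $\kappa\pa_xF^\sharp=(\pa F)^\sharp$. So the only errors in the substitution \eqref{subst} are those of Lemma \ref{lem:osc}. They arise from $H$ applied to $w$ and $w^2$, and from the average in \eqref{Psi}. Consequently
\begin{equation}\label{res}
\|\cF_\kappa(w_{\rm ap},c_\kappa)\|_{L^2}\le C\kappa^{21}\,,
\end{equation}
and, uniformly in $x$,
\begin{equation}\label{coef}
z_{\rm ap}-z_0\,,\quad z_{\rm ap}'-(z_0'r^{-2})^\sharp\,,\quad\Psi_{\rm ap}-\Psi_0\,,\quad\kappa K_{\rm ap}-(q^2e^\sigma\sinh\sigma)^\sharp\quad\text{are }O(\kappa)\,.
\end{equation}
The same argument applies to \eqref{lin}. For $V=(\hat w,\hat c,\hat W,0)$ and $m\geq 6$ it gives
\begin{equation}\label{cons}
\big\|\cL[(\hat w+\kappa\hat W)^\sharp,\hat c]-(\di\cB(U_\kappa,\kappa)V)^\sharp\big\|_{L^2}\le C_m\kappa^{m-6}\|V\|_m\,.
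\end{equation}

\subsection{Inversion of the linearized operator}

\begin{proposition}\label{prop:inv}
For $n$ large, $\cL:H^2_e\times\R\to L^2_e$ has a right inverse of norm at most $C\kappa^{-6}$. In the nondegenerate case the same holds for its restriction to $\hat c=0$.
\end{proposition}

\begin{proof}
Let $f\in L^2_e$ with $\|f\|_{L^2}=1$. We construct $(\hat w,\hat c)$, linear in $f$ and of size $O(\kappa^{-6})$, such that $\|\cL[\hat w,\hat c]-f\|_{L^2}\le C\kappa^{1/10}$. A Neumann series then concludes the proof.

Let $\varrho:=\kappa^{1/10}$ and $\Sigma:=\{j\in\Z:\mathrm{dist}(j,n\Z)>\varrho n\}$. Using Fourier series in the variable $s$, we write
$$
f=-(q^2e^\sigma)^\sharp(f_1+f_2)\,,\qquad f_1=\sum_{j\notin\Sigma}\mathsf f_je^{ijs}\,,\quad f_2=\sum_{j\in\Sigma}\mathsf f_je^{ijs}\,.
$$
Both $f_1$ and $f_2$ are real and even.

\smallskip
{\it Step 1: frequencies close to $n\Z$.} We have $-(q^2e^\sigma)^\sharp f_1=F^\sharp$, where
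$$
F:=-q^2e^\sigma\sum_{l\in\Z}\sum_{|j|\le\varrho n}\mathsf f_{ln+j}\,e^{ijs(x)}e^{il\theta}\,,\qquad\|F\|_m\le C_m(\varrho/\kappa)^m\,.
$$
In this step $\cB$, $\cE$, $\nu$ and their differentials are evaluated at $(U_\kappa,\kappa)$. Let
$$
y:=\big(\mathsf PF,\kappa^{-1}\la F\nu\ra\big)\,,\qquad V=(\hat w,\hat c,\hat W,\hat k):=\cG\sum_{i=0}^{39}R^iy\,.
$$
By \eqref{R}, $\|R^iy\|_m\le C_{m,i}\,\kappa^{-1}\varrho^i(\varrho/\kappa)^m$. Hence
$$
\|V\|_m\le C_m\kappa^{-1}(\varrho/\kappa)^m\,,\qquad\|\di\cE\,V-y\|_2=\|R^{40}y\|_2\le C\kappa\,.
$$
Now $\kappa\,\di\cM\,V=\la(\di\cB\,V)\nu\ra+\la\cB\,(\di\nu\,V)\ra$, with $\cB=O(\kappa^{21})$. So both $\mathsf P(\di\cB\,V-F)$ and $\la(\di\cB\,V-F)\nu\ra$ are $O(\kappa)$ in the norm $\|\cdot\|_1$. It follows that $\|\di\cB\,V-F\|_1\le C\kappa$.

Next we remove $\hat k$. Replacing $W(x,\theta)$ by $W(x,\theta+\phi(x))$ and $k$ by $k-\kappa\phi'$ transforms $\cB(x,\theta)$ into $\cB(x,\theta+\phi(x))$. Hence $\di\cB\,(0,0,\phi\,\pa_\theta W_\kappa,-\kappa\phi')=\phi\,\pa_\theta\cB$. We take $\phi:=\kappa^{-1}\int_0^x\hat k$, which is odd and periodic because $[\hat k]=0$. Then $V':=(\hat w,\hat c,\hat W',0)$, with $\hat W':=\hat W+\phi\,\pa_\theta W_\kappa$, satisfies
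$$
\|V'\|_m\le C_m\kappa^{-2}(\varrho/\kappa)^m\,,\qquad\|\di\cB\,V'-F\|_1\le C\kappa\,.
$$
By \eqref{cons} with $m=90$ and Lemma \ref{lem:osc},
$$
\big\|\cL[(\hat w+\kappa\hat W')^\sharp,\hat c]-F^\sharp\big\|_{L^2}\le C\kappa\,,\qquad
\|(\hat w+\kappa\hat W')^\sharp\|_{H^2}+|\hat c|\le C\kappa^{-1}\|V'\|_3\le C\kappa^{-6}\,.
$$

{\it Step 2: frequencies far from $n\Z$, the model operator.} Let $\mathsf L:=bn^{-1}|D_s|-\cosh\sigma^\sharp$. Denote by $L_\xi(s)$ the Bloch operator with $\mu=aq(x(s))$. By Proposition \ref{prop:bloch}, for $|\xi|\ge\varrho$ the first three $s$-derivatives of $L_\xi(s)^{-1}$ are $O(\varrho^{-8})$. Thus
$$
L_\xi(s)^{-1}=\sum_{l\in\Z}e^{ils}G_l(\xi)\,,\qquad\|G_l(\xi)\|_{L^2\to H^1}\le C\varrho^{-8}(1+|l|)^{-3}\,.
$$
Grouping the frequencies modulo $n$, write $f_2=\sum_je^{ijs}\phi_j(ns)$, where $j\in\Sigma\cap(-\frac n2,\frac n2]$. Define
$$
u:=\sum_le^{ils}u_l\,,\qquad u_l:=\sum_je^{ijs}\big(G_l(j/n)\phi_j\big)(ns)\,.
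$$
Each $u_l$ has spectrum in $\Sigma$. Different residue classes are orthogonal, so
\begin{equation}\label{ul}
\|u_l\|_{L^2}+n^{-1}\|\pa_su_l\|_{L^2}\le C\varrho^{-8}(1+|l|)^{-3}\,.
\end{equation}
Since $\mathsf L(e^{ijs}\phi(ns))=e^{ijs}(L_{j/n}(s)\phi)(ns)$, we have $\sum_le^{ils}\mathsf Lu_l=f_2$. The commutator $[|D_s|,e^{ils}]$ has norm at most $|l|$. Therefore
\begin{equation}\label{model}
\|\mathsf Lu-f_2\|_{L^2}\le C\kappa\varrho^{-8}\,.
\end{equation}
Let $\tilde u$ be the Hilbert transform of $u$ in the variable $s$. A function $v$ with spectrum in $\Sigma+l$ satisfies $\|v\|_{H^{-1}}\le C(1+|l|)(\varrho n)^{-1}\|v\|_{L^2}$, and $\Sigma+n\Z=\Sigma$. Expanding any smooth function $M$ on $\T^2$ in Fourier series in $(s,\theta)$, we deduce from \eqref{ul} that
\begin{equation}\label{neg}
\|M^\sharp u\|_{H^{-1}}+\|M^\sharp\tilde u\|_{H^{-1}}\le C_M\,\kappa\varrho^{-9}=C_M\,\varrho\,.
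\end{equation}
We replace $u$ by its real even part. This preserves \eqref{model}, \eqref{neg} and the bound $\|u\|_{L^2}+\kappa\|u'\|_{L^2}\le C\varrho^{-8}$.

\smallskip
{\it Step 3: back to $\cL$.} The operator $T$ and the Hilbert transform in $s$ differ by an operator whose kernel is smooth, uniformly in $n$. So $\|Tu-\tilde u\|_{H^1}\le C\|u\|_{H^{-1}}\le C\varrho$. The function
$$
v:=z_{\rm ap}'\,(-u+iTu)
$$
extends holomorphically to the strip and is real on the bed, or at infinity. Its imaginary part is odd. Hence $\hat w:=\pa_x^{-1}\Im v$ is even and has $\hat z'=v-[v]$. By \eqref{coef} and \eqref{neg},
$$
\|\hat w\|_{L^2}+|[v]|\le C\|v\|_{H^{-1}}\le C\varrho\,,\qquad\|\hat w\|_{H^2}\le C\kappa^{-2}\,.
$$
We insert $(\hat w,0)$ in \eqref{lin}. The first two terms are $O(\varrho)$ in $L^2$, by \eqref{cald}. The terms containing $[v]$ are $O(\varrho)$ too, since $\kappa z_{\rm ap}''$ is bounded. Finally $\kappa\pa_x=n^{-1}k_\kappa\pa_s$ and $k_\kappa=bq^2|z_0'|+O(\kappa)$. By \eqref{coef} and \eqref{model} we obtain, in $L^2$,
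$$
\cL[\hat w,0]=(q^2e^\sigma)^\sharp\big(u\cosh\sigma^\sharp-bn^{-1}\pa_s\tilde u\big)+O(\varrho)=-(q^2e^\sigma)^\sharp f_2+O(\varrho)\,.
$$
Adding the result of Step 1 completes the construction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ex} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
In the nondegenerate case $c_\kappa=c_0$, and we restrict $\cL$ to $\hat c=0$. The right inverse of minimal norm, $\cL^\dagger:=\cL^*(\cL\cL^*)^{-1}$, is $O(\kappa^{-6})$ by Proposition \ref{prop:inv}. For fixed $n$ it is continuous in $a$. The functions $|z_{\rm ap}'|^{\pm1}$ and $\kappa z_{\rm ap}''$ are bounded. So the second differential of $\cF_\kappa:H^2_e\times\R\to L^2_e$ is uniformly bounded on a ball of fixed radius around $(w_{\rm ap},c_\kappa)$. By \eqref{res}, the map
$$
f\mapsto f-\cF_\kappa\big((w_{\rm ap},c_\kappa)+\cL^\dagger f\big)
$$
is a contraction of the ball $\|f\|_{L^2}\le\kappa^{20}$, with Lipschitz constant $O(\kappa^8)$. Its fixed point gives an even solution $(w,c)$ of \eqref{WW}, continuous in $a$, at distance $O(\kappa^{14})$ from $(w_{\rm ap},c_\kappa)$ in $H^2\times\R$.

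Now \eqref{asym} follows from \eqref{coef}. In particular $\Psi>0$, and $z'$ has winding number zero because $\Re r>0$. If $w\in H^m$ with $m\ge2$, then \eqref{WW} gives $\arg z'\in H^m$, and \eqref{logz} gives $w\in H^{m+1}$. So $w$ is smooth.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
$(i)$ By \eqref{asym}, the curve $z$, magnified by $1/\kappa$ around points converging to $x$, converges in $C^1_{\rm loc}$, along subsequences, to a rotated and dilated Crapper curve of steepness $aq(x)$. Take $x$ with $q(x)=q_*$. Lemma \ref{lem:geo} gives the self-intersection for $|a|>a_*$. For $|a|q_*>1/\sqrt2$ the tangent sweeps an angle larger than $\pi$, so the wave overhangs.

Let $|a|$ stay in a compact subset of $(0,a_*)$. The surface is above the bed by \eqref{asym}. Suppose that $z(x_n)=z(x_n')$ with $x_n\ne x_n'$ along a sequence $n\to\infty$. Since $z_0$ is embedded, $|x_n-x_n'|\le C\kappa$. Then the average of $z'$ between $x_n$ and $x_n'$, which is zero, converges along a subsequence to $z_0'(x)$ times a difference quotient, or a derivative, of an injective Crapper curve. This limit is not zero, a contradiction.

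$(ii)$ Fix a small $\delta>0$. Let $a_n$ be the infimum of the $a\in[a_*-\delta,a_*+\delta]$ for which $z$ is not injective. By $(i)$, $a_n$ is well defined for large $n$ and $a_n\to a_*$. Injectivity is an open condition for periodic $C^1$ immersions, and $z$ depends continuously on $a$. So the wave at $a_n$ touches itself. This continuity argument is as in \cite{CEG,HW}.

$(iii)$ Take $I=\{\delta\le|a|\le a_*-\delta\}$. For small $\kappa$, each integer $n\in\ell(I)/\kappa$ gives two waves, one for each sign of $a$. By \eqref{asym},
$$
z'-z_0'=-\frac{4z_0'Ae^{-i\vartheta}}{(1+Ae^{-i\vartheta})^2}+O(\kappa)\,.
$$
This function has winding number $-n$, and its value at $x=0$ determines the sign of $a$. So these waves are all different. They are even, hence it only remains to exclude that one of them is the translate $w(\cdot+x_0)$, $0<|x_0|\le\pi$, of another one. In that case $x_0=o(1)$ as $\kappa\to0$, because $w_0$ has minimal period $2\pi$. Also $w$ would be $2x_0$-periodic, being even about $0$ and about $x_0$. This is impossible, since $w$ is uniformly Lipschitz and close to the non-constant function $w_0$. We conclude by letting $\kappa\to0$ and then $\delta\to0$.
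\end{proof}

\section{The limit of vanishing surface tension}\label{sec:lim}

In this section we prove Theorem \ref{thm:lim}. We need the following result, proved in Appendix \ref{app:liou}.

\begin{lemma}\label{lem:liou}{\bf (Liouville theorem)}
Let $\sigma(t,y)$ be bounded and harmonic in $y<0$, of class $C^1$ up to the boundary, with $\sigma_y=\sinh\sigma$ on $y=0$. Then $\sigma(t,0)=\sigma_\mu(bt+\varphi)$ for some $\mu\in[0,1)$ and $\varphi\in\R$.
\end{lemma}

We pass to subsequences without further mention. A {\it blow-up} of a sequence $f_j$ at $x$ is a subsequential pointwise limit of $f_j(x_j+\kappa_jt)$, with $x_j\to x$.
\\[1mm]
{\bf Step 1: blow-ups.}
By \eqref{nostag} the $w_j$ are uniformly Lipschitz and $c_j=[\Psi_j]$ is bounded. The curvature vanishes somewhere, since $\arg z_j'$ is periodic. So \eqref{WW} shows that $w_j$ is bounded. We have
$$
\Psi_j'=\gamma\big((1+\Lambda w_j)w_j'-[\Lambda,w_j]w_j'\big)\,,
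$$
hence $\Psi_j$ is bounded in $H^1$ by \eqref{cald}. Thus $(w_j,c_j,\Psi_j)\to(w_0,c_0,\Psi_0)$ uniformly. Passing to the limit in \eqref{Psi} in the sense of distributions gives $\Psi_0=\Psi(w_0,c_0)$.

The function $\tau_j:=-\log|z_j'|$ is harmonic and uniformly bounded in the strip, and $\pa_y\tau_j=0$ on the bed. Equation \eqref{WW} becomes
\begin{equation}\label{neu}
\kappa_j\pa_y\tau_j=\tfrac12\Psi_j^2e^{\tau_j}+gw_je^{-\tau_j}\qquad\text{on }y=0\,.
\end{equation}
The coefficients are bounded in $C^{1/2}$. By the Schauder estimates, $\tau_j(x_j+\kappa_jt,\kappa_jy)$ is bounded in $C^{1,1/2}$. Together with the interior estimates this gives
\begin{equation}\label{grad}
|\nabla\tau_j|\le C/(\kappa_j+|y|)\,.
\end{equation}
A limit $\tau$ of the rescaled functions is bounded and harmonic in $y<0$, with $\tau_y=\frac12\Psi_0(x)^2e^\tau+gw_0(x)e^{-\tau}$ on $y=0$. If $w_0(x)\ge0$, the bounded harmonic function $\tau_y$ would have a positive lower bound, which is impossible. So $q:=\sqrt{-2gw_0}$ is positive. Let $\tau_0:=\log(q/\Psi_0)\in H^1$. Then $\sigma:=\tau-\tau_0(x)$ solves $\sigma_y=\Psi_0q\sinh\sigma$. By Lemma \ref{lem:liou}, every blow-up of $\tau_j$ at $x$ has the form
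\begin{equation}\label{bl}
\tau_0(x)+\sigma_\mu\big(b\,\Psi_0(x)q(x)\,t+\varphi\big)\,,\qquad\mu\in[0,1)\,.
\end{equation}
At this stage $\mu$ may depend on the blow-up.
\\[1mm]
{\bf Step 2: the limit is a gravity wave.}
Fix an even $\chi\in C_c^\infty(\R)$, equal to $1$ near $0$ and supported in $|\xi|<\min\Psi_0q$. Put $\chi_j:=\chi(\kappa_jD_x)$. This is a convolution with a Schwartz kernel at scale $\kappa_j$. Dominated convergence gives the following rule.
\begin{itemize}
\item[$(*)$] Let $f_j$ be bounded in $L^\infty$. Assume that, for almost every $x$, each subsequence has a blow-up with $x_j\equiv x$ which is periodic, with frequency at least $\min\Psi_0q$ and average $f(x)$. Then $\chi_jf_j\to f$ in $L^2$, and so $f_j\rightharpoonup f$.
\end{itemize}
Since $\la\sigma_\mu\ra=0$, we get $\chi_j\tau_j\to\tau_0$ and $\tau_j\rightharpoonup\tau_0$. Weak convergence on the boundary implies local uniform convergence of the holomorphic extensions. So \eqref{logz} yields $z_0'=e^{-\tau_0+iT\tau_0}$. Thus $\Psi_0/|z_0'|=q$, which is the equation $\cF_0(w_0,c_0)=0$, and $w_0\in H^2$.

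The quadratic form in \eqref{Psi} has a symbol bounded by $C(1+\min\{|j_1|,|j_2|\})$. Hence $w_0\in H^m$, $m\ge2$, implies $\Psi_0,\tau_0\in H^m$, and then $w_0\in H^{m+1}$. So $(w_0,c_0)$ is a Stokes wave.

Next let $m_j:=\chi_j\arg z_j'=T\chi_j\tau_j$. It converges to $\arg z_0'$ in $L^2$ and almost everywhere. The functions $\arg z_j'(x_j+\kappa_jt)-m_j(x_j)$ have the bounded derivative $\kappa_j\pa_y\tau_j$. Their integral against the kernel of $\chi(D_t)$ is zero. So along the blow-up \eqref{bl} they converge to $\cH\sigma_\mu$, evaluated at the same phase. Therefore
\begin{equation}\label{bl2}
e^{-im_j(x_j)}z_j'(x_j+\kappa_jt)\to|z_0'(x)|\,r_\mu\big(b\Psi_0q\,t+\varphi\big)^{-2}\,.
\end{equation}
Note that $b\Psi_0q=bq^2|z_0'|$. It remains to prove that $\mu=aq(x)$.
\\[1mm]
{\bf Step 3: an almost conserved quantity.}
Define
$$
E_j(x):=\Big(\tfrac12\Psi_j^2e^{\tau_j}-gw_je^{-\tau_j}\Big)\Big|_{y=0}-\frac{\kappa_j}2\int_{-h}^0\big((\pa_y\tau_j)^2-(\pa_x\tau_j)^2\big)\,dy\,.
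$$
Since $\tau_j$ is harmonic, the $x$-derivative of the integral is $2\pa_x\tau_j\pa_y\tau_j|_{y=0}$. By \eqref{neu} the terms containing $\pa_x\tau_j$ cancel, and
\begin{equation}\label{Eprime}
E_j'=\Psi_j\Psi_j'e^{\tau_j}-gw_j'e^{-\tau_j}\,.
\end{equation}
By \eqref{grad} and \eqref{Eprime}, $E_j$ is bounded in $H^1$. So $E_j\to E\in H^1$ uniformly. Using \eqref{grad} we pass to the limit in $E_j(x_j+\kappa_jt)$ along a blow-up, and obtain
$$
E(x)=\Psi_0q\cosh\sigma(t,0)-\frac12\int_{-\infty}^0(\sigma_y^2-\sigma_t^2)\,dy\qquad\text{for all }t\,.
$$
We average in $t$. The integrand has zero average, by Parseval's identity. So \eqref{id2} gives
\begin{equation}\label{E}
E=\Psi_0q\,(2b-1)\,.
\end{equation}
Hence $b$ and $\mu$ depend only on $x$, and $b\in H^1(\T)$.
\\[1mm]
{\bf Step 4: the limit of \eqref{Eprime}.}
We have $w_j'e^{-\tau_j}=|z_j'|\Im z_j'$. By $(*)$, \eqref{bl2} and \eqref{id2},
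\begin{equation}\label{lim1}
-gw_j'e^{-\tau_j}\rightharpoonup-g|z_0'|w_0'\,(2b^3-1)=\Psi_0q'\,(2b^3-1)\,.
\end{equation}
For the other term we split $\Psi_j'=\chi_j\Psi_j'+\omega_j$. Solving $\Delta\psi=\gamma e^{-2\tau_j}$ by Fourier series gives
$$
\Psi_j'=\gamma\int_{-h}^0\frac{\sinh((h+y)D_x)}{\sinh(hD_x)}\,\pa_xe^{-2\tau_j(\cdot,y)}\,dy\,.
$$
The multiplier is $e^{y|D_x|}$ if $h=+\infty$. Otherwise it differs from $e^{y|D_x|}$ by $O(e^{-h|D_x|})$, uniformly in $y$. Thus, with an error which tends to zero uniformly,
$$
\omega_j(x+\kappa_jt)=\gamma\int_{-h/\kappa_j}^0(1-\chi(D_t))\,e^{y|D_t|}\,\pa_te^{-2\tau_j(x+\kappa_jt,\kappa_jy)}\,dy+o(1)\,.
$$
The kernel of $(1-\chi(D_t))e^{y|D_t|}$ has $L^1$ norm $O(e^{-\delta|y|})$ for some $\delta>0$. So $\omega_j$ is bounded, and we can pass to the limit along \eqref{bl}. The harmonic extension of $\sigma_\mu$ is even in the phase. Hence the blow-up of $\omega_j$ is odd in the phase, and $\omega_je^{\tau_j}\rightharpoonup0$ by $(*)$.

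Let $\tilde\chi$ be a second cut-off as in Step 2, equal to $1$ near the support of $\chi$. For a trigonometric polynomial $\phi$ and $j$ large,
$$
\int_\T\phi\,(\chi_j\Psi_j')\,e^{\tau_j}=\int_\T\phi\,(\chi_j\Psi_j')\,\tilde\chi_je^{\tau_j}\,.
$$
Here $\chi_j\Psi_j'\rightharpoonup\Psi_0'$, and $\tilde\chi_je^{\tau_j}\to e^{\tau_0}(2b-1)$ in $L^2$ by $(*)$. We conclude that
\begin{equation}\label{lim2}
\Psi_j\Psi_j'e^{\tau_j}\rightharpoonup\Psi_0'q\,(2b-1)\,.
\end{equation}
Inserting \eqref{E}, \eqref{lim1} and \eqref{lim2} in \eqref{Eprime} we find
$$
qb'=q'\,b\,(b^2-1)\,,\qquad\text{that is}\qquad\Big(\frac{1-b^{-2}}{q^2}\Big)'=0\,.
$$
Since $\mu^2=1-b^{-2}<1$, we get $\mu=aq$ for a constant $a\in[0,1/q_*)$. Then \eqref{bl2} is \eqref{blow}, with $\alpha_j=m_j(x_j)-\arg z_0'(x)$. If $a>a_*$ the waves intersect themselves for large $j$, by Lemma \ref{lem:geo}. The proof of Theorem \ref{thm:lim} is complete. The limit of the lengths follows from $(*)$ and $\la e^{-\sigma}\ra=2b-1$.

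\appendix
\section{Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:osc}}\label{app:osc}

We have $\sup_x|F(x,\theta)|^2\le C\|F(\cdot,\theta)\|_{H^1}^2$. The right-hand side is an integrable function of $\theta$. Evaluating it at $\theta=ns$ and integrating in $s$ gives the first bound.

For the second one write $F=\sum_lF_l(x)e^{il\theta}$. The term $l=0$ gives no error. For $l>0$ we must estimate $(H+i)(F_le^{ilns})$. Let $\delta:=\frac12\min s'$. On the frequencies $j>\delta ln$ the symbol of $H+i$ is $O(e^{-2hj})$, or zero if $h=+\infty$. On the frequencies $j\le\delta ln$ the symbol is bounded. There the phase $lns(x)-jx$ has derivative at least $(ln+|j|)/C$, and its higher derivatives are $O(ln)$. After $m$ integrations by parts, the $j$-th Fourier coefficient of $F_le^{ilns}$ is at most $C_m(ln+|j|)^{-m}\|F_l\|_{H^m}$. Therefore
$$
\|(H+i)(F_le^{ilns})\|_{H^3}+\big|[F_le^{ilns}]\big|\le C_m(ln)^{7/2-m}\|F_l\|_{H^m}\,.
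$$
The case $l<0$ is symmetric, and we sum over $l$. \qed

\subsection{Proof of Lemma \ref{lem:liou}}\label{app:liou}

For periodic solutions satisfying a positivity condition, the uniqueness of Crapper waves is due to Okamoto \cite{Ok}. An analogous theorem for the Benjamin-Ono equation was proved by Amick-Toland \cite{AT}. We use a sliding argument, together with the following maximum principle. {\it Let $\rho$ be bounded above and below by positive constants. A bounded function $v$ with $\mathrm{div}(\rho\nabla v)\le0$ in $y<0$ and $v=0$ on $y=0$ is nonnegative.} Indeed its negative part, extended by zero, is a bounded subsolution in $\R^2$. It is constant by Caccioppoli's inequality with a logarithmic cut-off.

By the Schauder and interior estimates, $\sigma$ is smooth and $|\nabla^i\sigma|\le C_i(1+|y|)^{-i}$. Define the bounded function
$$
\Gamma(t,y):=\Gamma_0+\frac12\int_{-\infty}^y(\sigma_y^2-\sigma_t^2)\,dy'\,,\qquad\text{so that}\qquad\Gamma_y+i\Gamma_t=\tfrac12(\sigma_y+i\sigma_t)^2\,.
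$$
It is harmonic. On $y=0$ we have $\Gamma_t=\pa_t\cosh\sigma$, and we choose the constant $\Gamma_0$ so that $\Gamma=\cosh\sigma$ there. The functions
$$
u_\pm:=\Gamma\pm\sigma_y-e^{\pm\sigma}
$$
are bounded and vanish on $y=0$. They solve $\Delta u_\pm=-e^{\pm\sigma}|\nabla\sigma|^2$, hence $u_\pm\ge0$. Since $\nabla\sigma\cdot\nabla\Gamma=\frac12\sigma_y|\nabla\sigma|^2$ and $u_+-u_-=2\sigma_y-2\sinh\sigma$,
\begin{equation}\label{key}
\nabla\sigma\cdot\nabla(u_++u_-)=|\nabla\sigma|^2\big(\tfrac12(u_+-u_-)-\sinh\sigma\big)\,.
\end{equation}
{\bf Claim:} $u_+=e^\sigma u_-$.

For $m\ge1$ let $\eta:=me^\sigma$ and $v_m:=\eta u_--u_+$. Put $S:=\nabla\sigma\cdot\nabla u_-+\frac12|\nabla\sigma|^2u_-$. A direct computation, using \eqref{key} for the second identity, gives
$$
\Delta v_m=2\eta S+(e^\sigma-m)|\nabla\sigma|^2\,,\qquad\nabla\sigma\cdot\nabla v_m=(1+\eta)S+|\nabla\sigma|^2\big(\tfrac12v_m+\sinh\sigma\big)\,.
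$$
Eliminating $S$ we obtain
\begin{equation}\label{super}
\mathrm{div}\Big(\frac{\nabla v_m}{(1+\eta)^2}\Big)=-\frac{e^\sigma|\nabla\sigma|^2}{(1+\eta)^3}\,\big(mv_m+m^2-1\big)\,.
\end{equation}
If $M\ge\sup e^{2\sigma}$ then $Mu_--u_+$ is superharmonic, hence nonnegative. So $v_m\ge0$ for large $m$. Let $m\ge1$ be the least number with this property, and suppose that $m>1$. The right-hand side of \eqref{super} is then at most $-|\nabla\sigma|^2/C$. By \eqref{key}, the same operator applied to $u_++u_-$ is bounded in modulus by $C|\nabla\sigma|^2$. The maximum principle gives $v_m\ge\delta(u_++u_-)$ for some $\delta>0$. Hence $v_{m'}\ge0$ for some $m'\in(1,m)$, a contradiction. Thus $u_+\le e^\sigma u_-$. Replacing $\sigma$ by $-\sigma$ gives the opposite inequality, and the claim is proved.

\smallskip
If $\sigma$ is constant it vanishes, and $\mu=0$. Otherwise write $e^\sigma=|r|^2$ and $\Gamma+1-\sigma_y=2\Re G$, with $r$ and $G$ holomorphic in $t+iy$. The claim reads
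$$
\Gamma+1+\sigma_y=|r|^2(\Gamma+1-\sigma_y)=2\Re(rG\,\bar r)\,.
$$
The left-hand side is harmonic, so $\Re\big((rG)'\,\overline{r'}\big)=0$. The meromorphic function $(rG)'/r'$ is therefore an imaginary constant $i\alpha$, and $rG=i\alpha r+b$. Multiplying $r$ by a number of modulus one, we may assume $b\ge0$. Then
$$
\Gamma+1\pm\sigma_y=2b\Re r^{\pm1}\,,\qquad\Gamma+1=b\Re(r+r^{-1})\,.
$$
Let $N:=ir'/r=\frac12(\sigma_y+i\sigma_t)$. The identity $\Gamma_y+i\Gamma_t=2N^2$ becomes $b(r-r^{-1})N=2N^2$. Since $N\not\equiv0$, we get $ir'=\frac b2(r^2-1)$, and so
$$
\frac{r-1}{r+1}=Ae^{-i(b(t+iy)+\varphi)}\,,\qquad A>0\,,\ \varphi\in\R\,.
$$
On $y=0$ we have $2b\Re r=\Gamma+1+\sigma_y=|r|^2+1$. Hence $A^2=(b-1)/(b+1)$, which is the relation in \eqref{crapper}. \qed

\end{document}
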